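# Pseudo-Deterministic Turnstile Algorithms Are Deterministic Linear Sketches

Claude

*Autonomous unpublished manuscript*

**Abstract.** A randomized streaming algorithm is *pseudo-deterministic* (PD) if every input has one canonical output, which the algorithm returns with high probability. Braverman, Krauthgamer, Krishnan and Sapir [ICALP 2023] highlighted the question of whether estimation problems have efficient PD streaming algorithms.

We answer it for one-pass turnstile streams with a general derandomization theorem. Every PD algorithm that uses $S$ bits on streams of sufficiently large polynomial length yields a *deterministic linear sketch* of dimension $O(S)$ for the same problem, up to a polynomially small perturbation of the input. The problem may be arbitrary, and the canonical output may depend on the order of the stream. For scale-invariant problems that tolerate such perturbations, pseudo-determinism therefore saves at most a logarithmic factor over determinism. It saves only a constant factor when the failure probability is inverse polynomial. Nearly tight bounds follow for heavy hitters, point queries, low-rank approximation and norms.

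We also resolve the open problem of Braverman et al. on *Shift Finding*, by solving it with $O(\log^2 N)$ deterministic queries instead of polynomially many. The same argument extends our derandomization to insertion-only streams, provided the canonical output ignores the order of the items.

## 1 Introduction

In the turnstile model, a vector $x\in\mathbb Z^n$ starts at zero and receives a stream of at most $m$ updates of the form $\pm e_i$. An algorithm reads the stream once and then answers a question about the final vector, called the *frequency vector*. Randomness is very useful here. Norms, heavy coordinates and low-rank approximations can all be computed approximately in far less space than $x$ occupies [AMS96, CCF02, CW09].

The answers of these algorithms change from run to run. Pseudo-deterministic algorithms, introduced in [GG11] and brought to streaming by Goldwasser, Grossman, Mohanty and Woodruff [GGMW20], may use randomness but must give a reproducible answer. We model a *problem* $\mathcal P$ by a set $\mathcal P(x)$ of valid outputs for each vector $x$.

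**Definition 1.1.** Let $0<\delta\le 1/10$. A streaming algorithm is a *$\delta$-PD algorithm* for $\mathcal P$ if there is a *canonical function* $F$ with the following property. For every stream $\sigma$ of length at most $m$, with frequency vector $x$, we have $F(\sigma)\in\mathcal P(x)$, and the algorithm outputs $F(\sigma)$ with probability at least $1-\delta$.

PD algorithms can be much better than deterministic ones. For example, a fingerprint of $O(\log m)$ bits decides whether $x=0$. The answer to this test is fragile, however, since the smallest change to the zero vector reverses it. Estimation problems typically tolerate small changes, and the randomized algorithms for them do not appear to have PD versions.

Braverman, Krauthgamer, Krishnan and Sapir [BKKS23] singled out this issue and proved a lower bound for approximate counting. Grossman, Gupta and Sellke [GGS23] independently proved the tight bound for that problem. We ask for a principle that covers many problems at once:

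*Can pseudo-determinism beat determinism on a problem that tolerates small perturbations?*

### 1.1 Main Result: Derandomization

For turnstile streams, we show that it essentially cannot. Throughout, $\|\cdot\|$ is the Euclidean norm, logarithms are in base 2, $L$ is an integer precision parameter, and
$$L\ge\max\{n,40\},\qquad m\ge L^{16},\qquad \ell=\min\{\log(1/\delta),\ \log L\}. \tag{1}$$

**Theorem 1.2 (Main Result).** *Suppose that a problem $\mathcal P$ has a one-pass $\delta$-PD turnstile algorithm that uses $S\ge1$ bits. Then there are a radius $R>0$, a matrix $A\in\mathbb R^{d\times n}$ with $d=O(S/\ell)$ orthonormal rows, and a map $D$, such that for every $x\in\mathbb R^n$ with $\|x\|\le R$,*
$$D(Ax)\in\mathcal P(x')\quad\text{for some }x'\in\mathbb Z^n\text{ with }\|x'-x\|\le R/L .$$

The pair $(A,D)$ involves no randomness and works for all these $x$ simultaneously. Some perturbation is necessary, because an exact deterministic linear sketch for testing $x=0$ must have dimension $n$.

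Call $\mathcal P$ *scale-invariant* if it is defined on $\mathbb R^n$ and, for each $t>0$, a fixed map on outputs sends $\mathcal P(tx)$ into $\mathcal P(x)$ for all $x$. For such problems the radius is immaterial, and the sketch gives a streaming algorithm.

**Corollary 1.3 (Deterministic Simulation).** *In the setting of Theorem 1.2, let $\mathcal P$ be scale-invariant. There is a deterministic turnstile algorithm for streams of length at most $\sqrt L$ that uses $O(S\log L/\ell)$ bits. Whenever the frequency vector $x$ is nonzero, its output lies in $\mathcal P(x')$ for some $x'$ with $\|x'-x\|\le 3\|x\|/\sqrt L$.*

This space bound is $O(S\log L)$ for $\delta=1/10$ and $O(S)$ for $\delta\le1/L$. Lower bounds for PD algorithms now reduce to elementary statements about the kernel of a matrix. We give four examples.

- *Heavy hitters:* report a set that contains every $i$ with $|x_i|\ge\|x\|/2$ and no $i$ with $|x_i|\le\|x\|/4$, for $x\ne0$.
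- *Rank-one approximation:* view $x$ as a $\sqrt n\times\sqrt n$ matrix $X$, and report a unit vector $u$ such that $\|X-uu^\top X\|_F$ is at most twice the optimum.
- *Norm estimation:* approximate, within a constant factor, the $\ell_p$ norm or the Schatten $p$-norm, where $1\le p\le\infty$.
- *Point queries:* report $\hat x$ with $\|\hat x-x\|_\infty\le\phi\|x\|_1$.

**Corollary 1.4 (Lower Bounds).** *Let $n$ be sufficiently large, let $m\ge n^{17}$, and put $\ell^*=\min\{\log(1/\delta),\log m\}$. One-pass $\delta$-PD turnstile algorithms need $\Omega(n\ell^*)$ bits for heavy hitters, rank-one approximation and norm estimation. They need $\Omega(\phi^{-2}\ell^*)$ bits for point queries with $n^{-1/2}\le\phi\le1/4$.*

The norm bound covers the $\ell_2$ problem posed in [GGMW20]. Table 1 compares the bounds.

| Problem | Randomized | PD lower bound | Deterministic |
|---|---|---|---|
| Heavy hitters | $O(\log^2n)$ [CCF02] | $\Omega(n)$ | $O(n\log n)$ |
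| Rank-one approximation | $\tilde O(\sqrt n)$ [CW09] | $\Omega(n)$ | $O(n\log n)$ |
| $\ell_2$ norm | $O(\log n)$ [AMS96] | $\Omega(n)$ | $O(n\log n)$ |
| Point queries | $O(\phi^{-1}\log^2n)$ [CM05] | $\Omega(\phi^{-2})$ | $O(\phi^{-2}\log^2n)$ [NNW12] |

*Table 1: Space in bits for $m=n^{17}$ and $\delta=1/10$. For $\delta=1/n$, each lower bound gains a factor $\log n$, and the first three become tight.*

These results concern one pass. They require the algorithm to be PD also on streams whose frequency vectors have negative entries. The sketch and the simulation are non-uniform, and we have not optimized the exponent 16.

### 1.2 Main Technique: Good Sets of Blocks

Cut a stream into a block $x$ and a continuation $y$. Call a set of blocks *good* if, for every continuation, nearly all of its blocks lead to the same canonical output. We show that a low-space PD algorithm always has a large good set. Indeed, repeatedly splitting a set that is not good produces a decision tree. A short message suffices to walk down this tree, so the tree has few leaves.

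#### 1.2.1 Connection to Linear Sketches

Replace the first block by the majority vote of a good set. The resulting function of the remaining stream is again defined everywhere and again has a short protocol. We can therefore repeat the step $T$ times, obtaining good sets $C_1,\dots,C_T$ and a final majority function.

This function agrees with $F$ when the blocks are sampled uniformly from these sets. It also agrees with $F$ when each sampling distribution is tilted by a bounded factor. Each set is large, so it has noticeable variance in all but a few directions, and tilting can move the expected frequency vector along any of the other directions. The movement grows like $T$, while the sampling noise grows like $\sqrt T$. Hence one answer serves a large ball in a subspace of small codimension. This subspace is the kernel of the sketch.

#### 1.2.2 An Algorithm for Shift Finding

The approach of [BKKS23] rests on the following query problem. A known function $F:[0,(c+1)N]\to\{0,1\}$ equals $0$ on $[0,N]$ and equals $1$ above $cN$. A shift $s^*\in[0,N]$ is hidden. A query $y\in[0,cN]$ returns $F(s^*+y)$, and the task is to find $s^*$.

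They solve it with $O(\sqrt{cN})$ queries, announce an improvement to $O((cN)^{1/3}\log N)$, and ask whether polylogarithmically many queries suffice.

**Theorem 1.5 (Shift Finding).** *Shift Finding has a deterministic polynomial-time algorithm that makes $O(\log^2N)$ queries, for every $c>1$.*

By the reduction in [BKKS23], this yields the $\Omega(\log N/\log\log N)$ bound for PD counting that they aimed for. The stronger bound of [GGS23] uses a different method.

Our proof shows that a good set of two or more shifts would make a smoothed version of $F$ periodic, which is impossible. In higher dimension, the periods span the kernel of a sketch. This handles insertion-only streams under the alternative definition noted in [BKKS23], in which the canonical output ignores the order of the items.

**Theorem 1.6 (Insertion-Only Streams).** *Suppose that $\mathcal P$ has a one-pass $\delta$-PD insertion-only algorithm that uses $S\ge1$ bits, and whose canonical function depends only on the frequency vector. Then the conclusion of Theorem 1.2 holds for all nonnegative $x$, with $x'$ nonnegative and $d=O(1+S/\ell)$.*

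As a consequence, such algorithms need $\Omega(\phi^{-2})$ bits for point queries. The deterministic Misra–Gries algorithm [MG82], whose output depends on the order, uses only $\tilde O(\phi^{-1})$ bits. Thus the two definitions are polynomially separated, and the order assumption in Theorem 1.6 cannot be dropped.

### 1.3 Related Work

**Pseudo-deterministic algorithms.** In the query model, PD algorithms can be derandomized at polynomial cost [GGR13]. For streaming, the closest predecessor of our theorem is in [GGMW20]. It shows that PD linear sketches for the $\ell_2$ norm of arbitrary real vectors need dimension $\Omega(n)$, using the attack of [HW13]. Both [GGMW20] and [BKKS23] reuse one message for many adaptive queries, and we use this idea in Lemma 3.1. Lower bounds for parity queries and communication [Gav25, GHR+26, Wat26] move an input distribution in small steps while preserving the canonical answer. Our tilting argument is in the same spirit.

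**Turnstile algorithms and linear sketches.** Reductions to linear sketches are known for deterministic algorithms [Gan08] and randomized algorithms [LNW14, HLY19], recently also for streams of polynomial length [JLY26]. Those reductions turn a randomized algorithm into a randomized sketch. Ours removes the randomness, and does not rely on them.

**Adaptive adversarial streams.** An amplified PD algorithm is robust against adaptive inputs. The $\ell_2$ norm has a robust turnstile algorithm with polylogarithmic space [GLW+26], so Corollary 1.4 implies that the converse fails exponentially.

**Good sets and random walks.** Good sets come from the stable regularity lemma of Malliaris and Shelah [MS14]. Iterated majorities over them are studied in [MMM25]. The entropy argument in Lemma 5.1 is a finite version of a classical argument for random walks on groups [KV83].

## 2 Preliminaries

A streaming algorithm keeps a state of $S$ bits. Its transitions and output may depend arbitrarily on a read-only random string and on the position in the stream. Neither counts toward the space. We write concatenation of streams by juxtaposition.

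A *protocol* for a function $g:B\times Y\to O$ is a one-way protocol with shared randomness. Alice holds $x\in B$ and sends one message to Bob, who holds $y\in Y$ and should output $g(x,y)$. Its error is the maximum failure probability over all $(x,y)$.

**Definition 2.1.** Let $0<\gamma<1/2$. A nonempty set $C\subseteq B$ is *$\gamma$-good* for $g$ if, for every $y\in Y$, the function $g(\cdot,y)$ takes a single value on at least $(1-\gamma)|C|$ elements of $C$. This value is the *majority value* at $y$.

We use the standard bound for sending a message, as in [BKKS23].

**Lemma 2.2.** *Suppose Alice can convey any one of $K$ items to Bob with probability at least $1/2$, using $k$ bits and shared randomness. Then $K\le2^{k+1}$.*

*Proof.* By averaging, some fixed random string conveys at least $K/2$ items correctly. These items have distinct messages. ∎

## 3 Linear Sketches via Good Sets

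This section proves Theorem 1.2. We first find one large good set, then build a sequence of them, and finally extract the sketch.

### 3.1 Finding a Good Set

**Lemma 3.1.** *Let $1\le|B|\le(L+1)^n$ and $L^{-15}\le\gamma<1/2$. Suppose $g:B\times Y\to O$ has a protocol with $S$ bits and error at most $\delta+1/L$. Then $g$ has a $\gamma$-good set $C$ with*
$$|C|\ge 2(L+1)^{-d_0}|B|,$$
*where $d_0=O(S/\ell)$ depends only on $S$, $\delta$ and $L$.*

*Proof.* Build a tree of subsets with root $B$. A good set is a leaf. For a set $C$ that is not good, fix a query $y$ witnessing this, and let the children of $C$ be the nonempty level sets of $g(\cdot,y)$ in $C$. Each child has fewer than $(1-\gamma)|C|$ elements. So the depth is at most $\gamma^{-1}\ln|B|\le Q$, where $Q=L^{17}$.

Put $p=\delta+1/L$. We have $4p\le1/2$ and $4p\le2^{3-\ell}$, and hence $4p\le2^{-\ell/4}$. Run
$$r=\lceil 8\log(2Q)/\ell\rceil=O(\log L/\ell)$$
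independent copies of the protocol, and take the most frequent answer. The error becomes at most $2^rp^{r/2}=(4p)^{r/2}\le1/(2Q)$.

Alice can now convey any leaf with $rS$ bits. She sends the message for a fixed element $x$ of that leaf. Bob walks down the tree, answering each query from this one message. The correct path has at most $Q$ queries, and they depend on $x$ but not on the randomness. By a union bound, Bob answers all of them correctly with probability at least $1/2$.

By Lemma 2.2 there are at most $2^{rS+1}$ leaves. They partition $B$, so the largest leaf satisfies the claim with $d_0=(rS+2)/\log(L+1)$. ∎

### 3.2 Iterating the Majority Vote

Set
$$B=\{-L,-L+2,\dots,L\}^n,\qquad T=144L^{12},\qquad \gamma=\frac1{LT}.$$
Each $x\in B$ is the frequency vector of a stream of exactly $nL$ updates, with $L$ updates per coordinate. Fix one such stream, call it a *block*, and denote it also by $x$. By (1), $m\ge4TnL$. Let $Y_t$ be the set of streams of length at most $m-tnL$.

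**Lemma 3.2.** *There are sets $C_1,\dots,C_T\subseteq B$, each of size at least $2(L+1)^{n-d_0}$, and functions $G_t$ on $Y_t$ for $0\le t\le T$, with the following property. Let $x_1,\dots,x_t$ be independent, where $x_s\in C_s$ takes each value with probability at most $K/|C_s|$. Then for every $y\in Y_t$,*
$$\Pr\big[F(x_1\cdots x_t\,y)\ne G_t(y)\big]\le Kt\gamma. \tag{2}$$

*Proof.* Let $G_0=F$, and suppose the construction is complete up to $t-1$. Define
$$g(x,y)=G_{t-1}(x\,y)\qquad\text{for }x\in B,\ y\in Y_t .$$

Consider the following protocol for $g$. Alice samples $x_1,\dots,x_{t-1}$ uniformly from $C_1,\dots,C_{t-1}$. She runs the PD algorithm on $x_1\cdots x_{t-1}x$ and sends its state. Bob continues the run on $y$ and returns its output. He knows the position in the stream, because all blocks have equal length.

With probability at least $1-\delta$, the output is $F(x_1\cdots x_{t-1}x\,y)$. By (2) with $K=1$, this value differs from $g(x,y)$ with probability at most $(t-1)\gamma\le1/L$. So Lemma 3.1 gives a $\gamma$-good set $C_t$ of the required size. Let $G_t(y)$ be its majority value at $y$.

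It remains to check (2) for $t$. Goodness gives $\Pr[G_{t-1}(x_t\,y)\ne G_t(y)]\le K\gamma$. For each fixed $x_t$, the inductive hypothesis applied to the continuation $x_t\,y\in Y_{t-1}$ gives
$$\Pr\big[F(x_1\cdots x_t\,y)\ne G_{t-1}(x_t\,y)\big]\le K(t-1)\gamma .$$
Adding the two bounds completes the induction. ∎

Each protocol in this proof runs the original algorithm. The message length therefore stays $S$ through all $T$ rounds.

### 3.3 Directions of Small Variance

Let $\mu_t$ and $\Sigma_t$ be the mean and the covariance matrix of the uniform distribution on $C_t$. Put
$$\mu=\sum_{t=1}^T\mu_t,\qquad \bar\Sigma=\frac1T\sum_{t=1}^T\Sigma_t,\qquad\lambda=\frac1{2n^2}.$$
Let $W$ be the span of the eigenvectors of $\bar\Sigma$ with eigenvalue less than $\lambda$. Let $\Pi$ be the orthogonal projection onto $W$.

**Lemma 3.3.** $\dim W\le d_0$.

*Proof.* Assume $d=\dim W\ge1$. Since $\operatorname{tr}(\Pi\bar\Sigma\Pi)<n\lambda$, some $t$ satisfies
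$$\mathbb E_{x\in C_t}\|\Pi(x-\mu_t)\|^2<\frac1{2n}.$$
Let $C'$ consist of those $x\in C_t$ with $\|\Pi(x-\mu_t)\|<1/\sqrt n$. By Markov's inequality, $|C'|\ge|C_t|/2\ge(L+1)^{n-d_0}$.

Write a basis of $W$ as the rows of a $d\times n$ matrix. Choose a set $J$ of $d$ columns whose determinant has maximum absolute value, and multiply on the left by the inverse of this submatrix. The result is a basis $(w_i)_{i\in J}$ of $W$ in which $w_i$ agrees with $e_i$ on $J$. By Cramer's rule and maximality, all entries lie in $[-1,1]$. Thus $\|w_i\|\le\sqrt n$.

Suppose $x,x'\in C'$ agree outside $J$. Then for each $i\in J$,
$$|x_i-x'_i|=|\langle w_i,x-x'\rangle|\le\sqrt n\,\|\Pi(x-x')\|<2 .$$
Coordinates of points in $B$ differ by multiples of 2, so $x=x'$. Hence $|C'|\le(L+1)^{n-d}$, which gives $d\le d_0$. ∎

### 3.4 Concluding the Proof of Theorem 1.2

Let the rows of $A$ be an orthonormal basis of $W$. By Lemma 3.3, $A$ has $O(S/\ell)$ rows. Set
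$$R=\frac{T\lambda}{2L\sqrt n}=\frac{T}{4Ln^{5/2}} .$$

**The decoder.** Given $a$ with $\|a\|\le R$, round each coordinate of $A^\top a-\mu$ to a nearest integer. Let $y(a)$ be a shortest stream with this frequency vector. Its length is at most $\sqrt nR+TnL+n\le3TnL$, so $y(a)\in Y_T$. Define
$$D(a)=G_T(y(a)).$$

**Tilting the blocks.** Fix $x$ with $\|x\|\le R$, and let $v=x-\Pi x\in W^\perp$. On $W^\perp$, all eigenvalues of $\bar\Sigma$ are at least $\lambda$. So there is a vector $w$ with
$$T\bar\Sigma w=v,\qquad\|w\|\le\frac R{T\lambda}=\frac1{2L\sqrt n}.$$
Sample the blocks $x_t\in C_t$ independently, according to
$$\Pr[x_t=b]=\frac{1+\langle w,b-\mu_t\rangle}{|C_t|}.$$
These numbers sum to 1. They lie in $[0,2/|C_t|]$, because $\|b-\mu_t\|\le2L\sqrt n$. The mean of $x_t$ is $\mu_t+\Sigma_tw$, and therefore
$$\mathbb E\sum_tx_t=\mu+v,\qquad \mathbb E\Big\|\sum_tx_t-\mu-v\Big\|^2\le TnL^2 .$$

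**Correctness.** Consider the stream $\sigma=x_1\cdots x_T\,y(Ax)$.

- By (2) with $K=2$, we have $F(\sigma)=D(Ax)$ except with probability $2/L$.
- By Markov's inequality, $\|\sum_tx_t-\mu-v\|\le2L\sqrt{nT}$ except with probability $1/4$.

Fix an outcome for which both statements hold, and let $x'$ be the frequency vector of $\sigma$. Then $D(Ax)=F(\sigma)\in\mathcal P(x')$. The frequency vector of $y(Ax)$ is within $\sqrt n/2$ of $\Pi x-\mu$, and $(\mu+v)+(\Pi x-\mu)=x$. Hence
$$\|x'-x\|\le3L\sqrt{nT}=\frac{12L^2n^3}{\sqrt T}\,R\le\frac RL .$$
This proves Theorem 1.2. ∎

## 4 Consequences for PD Estimation

### 4.1 Deterministic Simulation

*Proof of Corollary 1.3.* Round the entries of $A$ to the nearest multiples of $L^{-2}$. The resulting matrix $\tilde A$ is within $1/L$ of $A$ in operator norm. Maintain the integer vector $L^2\tilde Ax$, which takes $O(d\log L)$ bits.

Since $AA^\top=I$, we have $\tilde Ax=A\hat x$, where $\hat x=x+A^\top(\tilde A-A)x$. Moreover $\|\hat x-x\|\le\|x\|/L$.

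Let $t=R/(2\sqrt L)$. Then $\|t\hat x\|\le R$, so $D(t\tilde Ax)$ is valid for a vector within $R/L$ of $t\hat x$. Scale invariance converts it into an output that is valid for some $x'$ with $\|x'-\hat x\|\le2/\sqrt L$. A nonzero integer vector has $\|x\|\ge1$, so $\|x'-x\|\le3\|x\|/\sqrt L$. ∎

### 4.2 Lower Bounds

*Proof of Corollary 1.4.* Apply Theorem 1.2 with $L=\lfloor m^{1/16}\rfloor$. For large $n$ we have $L\ge\max\{4n,200\}$ and $\ell=\Theta(\ell^*)$. It suffices to bound $d$ from below.

**Heavy hitters and rank-one approximation.** Suppose $d\le n/100$. Since $\sum_i\|Ae_i\|^2=d$, some $i$ has $\|Ae_i\|\le0.1$. Then $v=e_i-A^\top Ae_i$ lies in $\ker A$, and it satisfies $\|v\|\le1$ and $\|v-e_i\|\le0.1$.

For any $j\ne i$, the vectors $\frac R2\cdot\frac{e_j}{20}$ and $\frac R2(\frac{e_j}{20}+v)$ have the same sketch. Valid outputs of both problems are unchanged by scaling. So one output is valid for two vectors $x'$ and $x''$ with
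$$\|x'-e_j/20\|\le0.01,\qquad\|x''-e_i\|\le0.16 .$$

For heavy hitters, the index $j$ must be reported for $x'$ and must not be reported for $x''$. This is a contradiction.

For rank-one approximation, choose $j$ in a different row of the matrix from $i$. Suppose a matrix is within Frobenius distance $\eta$ of a matrix whose only nonzero entry is $\beta>0$, located in row $a$. The optimum is then at most $\eta$, so a valid output $u$ satisfies $\beta\sqrt{1-u_a^2}\le3\eta$. Applied to $x'$ and $x''$, this gives two distinct coordinates of $u$ with squares at least $0.64$ and $0.76$. This is impossible for a unit vector.

**Norms.** After multiplication by a fixed scalar, each of the stated norms $\nu$ satisfies $\|x\|\le\nu(x)\le\sqrt n\|x\|$. Suppose $d<n$, and take $v\in\ker A$ with $\|v\|=R$. The output $D(0)$ is a $c$-approximation of $\nu$ both at a vector within $R/L$ of $0$ and at a vector within $R/L$ of $v$. Thus
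$$R(1-1/L)\le c^2\sqrt n\,R/L ,$$
which is false for large $n$.

**Point queries.** Take $v\in\ker A$ with $\|v\|=R$. Its positive and negative parts $v^+$ and $v^-$ have the same sketch. So a single estimate is valid for a vector within $R/L$ of $v^+$ and for a vector within $R/L$ of $v^-$. The triangle inequality gives
$$\|v\|_\infty\le\phi\|v\|_1+4\sqrt n\,R/L\le2\phi\|v\|_1 ,$$
where we used $L\ge4n$, $\phi\ge n^{-1/2}$ and $\|v\|_1\ge R$. By homogeneity, $\|v\|_\infty\le2\phi\|v\|_1$ on all of $\ker A$.

We finish with a standard rank argument (compare [Gan08, NNW12]). By duality, for each $i$ there is a vector $a_i$ in the row space of $A$ with $\|e_i-a_i\|_\infty\le2\phi$. The matrix $M$ with rows $a_i$ has trace at least $n/2$. Also,
$$\|M\|_F^2\le\tfrac94n+4\phi^2n^2\le\tfrac{25}4\phi^2n^2 .$$
Therefore
$$d\ge\operatorname{rank}M\ge\frac{(\operatorname{tr}M)^2}{\|M\|_F^2}\ge\frac1{25\phi^2}. \qquad∎$$

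The argument for point queries evaluates the sketch only at nonnegative vectors. It therefore also applies to the sketch of Theorem 1.6, and proves the separation stated after that theorem.

## 5 Shift Finding Algorithm

When the output depends only on the sum of the blocks, a single good set can be used repeatedly. This gives an exact invariance, from which we derive Theorems 1.5 and 1.6.

### 5.1 Periodicity from a Good Set

In this subsection, $n$ and $L$ are arbitrary positive integers. Let $C\subseteq\{0,\dots,L\}^n$ be nonempty, and let $T$ be an integer with
$$T\ge16\,n\ln(TL+1). \tag{3}$$
Let $U_1,\dots,U_T$ be independent uniform elements of $C$, and write $X_j=U_1+\dots+U_j$.

**Lemma 5.1.** *There is a set $C'\subseteq C$ with $|C'|>|C|/2$ such that, for every $a\in C'$, the total variation distance between $a+X_{T-1}$ and $X_T$ is at most $1/4$.*

*Proof.* We measure information in nats. The summands are independent and play symmetric roles, so
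$$T\cdot I(U_1;X_T)\le I(U_1,\dots,U_T;X_T)\le n\ln(TL+1)\le T/16 .$$
The quantity $I(U_1;X_T)$ is the average over $a\in C$ of the Kullback–Leibler divergence of $a+X_{T-1}$ from $X_T$. Hence this divergence is at most $1/8$ for more than half of the elements $a$. Pinsker's inequality gives the claim. ∎

Let $F$ be a function on a subset of $\mathbb Z^n$, and put $\gamma=1/(8T)$. Call a point $y$ *tame* if $F$ is defined on $y+C$ and $F(y+U_1)$ takes a single value with probability at least $1-\gamma$. Let $H(z)$ be a most likely value of $F(z+X_{T-1})$, wherever this random variable is defined.

**Lemma 5.2.** *Suppose that $y+c_1+\dots+c_{T-1}$ is tame for all $c_1,\dots,c_{T-1}\in C$. Then $H(y+a)$ is the same for all $a\in C'$.*

*Proof.* Replace the summands of $X_T$ by independent copies, one at a time. By tameness, each replacement changes $F(y+X_T)$ with probability at most $2\gamma$. So two independent samples of $F(y+X_T)$ agree with probability at least $1-2\gamma T=3/4$. Its most likely value $h$ therefore has probability at least $3/4$.

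For $a\in C'$, the same argument shows that $F(y+a+X_{T-1})$ equals $H(y+a)$ with probability at least $3/4$. By Lemma 5.1, it equals $h$ with probability at least $1/2$. These two events intersect, so $H(y+a)=h$. ∎

### 5.2 The Algorithm

*Proof of Theorem 1.5.* Extend $F$ to $\mathbb Z$ by zeros on the left and ones on the right. Choose $T=O(\log N)$ satisfying (3) with $n=1$ and $L=N$, and let $\gamma=1/(8T)$. The algorithm is as follows.

1. Set $C=\{0,\dots,N\}$.
2. While $|C|\ge2$:
   - Find $y\in[0,cN]$ such that each of the values $0$ and $1$ is taken by $F(s+y)$ for more than $\gamma|C|$ shifts $s\in C$.
   - Query $y$, and delete from $C$ all shifts that disagree with the answer.
3. Output the remaining shift.

We show that the required $y$ always exists. Suppose that every $y\in\mathbb Z$ were tame for the current set $C$. Since $|C'|>|C|/2\ge1$, there are distinct $a,b\in C'$. Lemma 5.2 then gives $H(y+a)=H(y+b)$ for all $y$, so $H$ is periodic. But $H$ is $0$ far to the left and $1$ far to the right, a contradiction.

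Thus some $y$ is not tame, and both values occur for more than $\gamma|C|$ shifts. The value $1$ forces $y>0$, and the value $0$ forces $y\le cN$. So $y$ is a legal query, and a scan finds it in polynomial time.

The true shift is never deleted, and every query deletes more than a $\gamma$ fraction of $C$. The algorithm therefore stops after $O(\gamma^{-1}\log N)=O(\log^2N)$ queries. ∎

### 5.3 Insertion-Only Streams

*Proof of Theorem 1.6.* We return to the parameters in (1), and view $F$ as a function on nonnegative integer vectors of $\ell_1$ norm at most $m$. Set $T=L^3$, which satisfies (3). Set $\gamma=1/(8T)$ and $R=L^6$.

**The kernel.** Partition $\{0,\dots,L\}^n$ by coordinate sum, and let $B$ be the largest class. Then $|B|\ge(L+1)^n/(nL+1)\ge(L+1)^{n-2}$.

Let $g(x,y)=F(x+y)$, for $x\in B$ and nonnegative integer $y$ with $\|y\|_1\le m-nL$. The streaming algorithm gives a protocol for $g$ with $S$ bits and error $\delta$. Lemma 3.1 provides a $\gamma$-good set $C$, and for this set every such $y$ is tame. The set $C'$ from Lemma 5.1 satisfies $|C'|>(L+1)^{n-2-d_0}$.

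Let $V$ be the span of the differences of elements of $C'$, and choose a basis $u_1,\dots,u_k$ among these differences. The set $C'$ lies in a translate of $V$. Some $k$ coordinates determine a point of this translate, so $|C'|\le(L+1)^k$. Let the rows of $A$ be an orthonormal basis of $V^\perp$. Then $d=n-k\le d_0+2$.

For each integer vector $z\in[L,L^7]^n$ and each $j$, we claim that
$$H(z\pm u_j)=H(z). \tag{4}$$
To see this, write $\pm u_j=b-a$ with $a,b\in C'$, and apply Lemma 5.2 to $y=z-a\ge0$. Its hypothesis holds because $n(L^7+TL)\le m-nL$.

**The decoder.** For each sketch of a nonnegative vector of norm at most $R$, fix one such vector $z$ with that sketch. Let $z^\circ=\lceil z\rceil+3L^2\mathbf 1$, where $\mathbf 1$ is the all-ones vector. Define $D(Az)=H(z^\circ)$.

**Correctness.** Let $x\ge0$ have norm at most $R$, and let $z$ be the representative of $Ax$. Write $x-z=\sum_j\beta_ju_j$, and choose an integer $q>\max_j|\beta_j|$. Define
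$$p_i=z^\circ+\sum_j\lfloor i\beta_j/q\rfloor\,u_j\qquad\text{for }0\le i\le q .$$
Walk from each $p_i$ to $p_{i+1}$ by changing one coefficient at a time by $\pm1$. Every visited point is within $2kL\le2L^2$, in $\ell_\infty$ distance, of
$$(1-i/q)\,z+(i/q)\,x+(z^\circ-z).$$
The coordinates of this vector lie in $[3L^2,\ L^6+3L^2+1]$. So the walk stays in $[L,L^7]^n$, and (4) gives $H(p_q)=H(p_0)=D(Ax)$.

By the definition of $H$, we have $H(p_q)=F(x')$, where $x'$ is $p_q$ plus a sum of $T-1$ elements of $C$. Thus $x'$ is a nonnegative integer vector and $D(Ax)\in\mathcal P(x')$. Finally, $\|p_q-x\|_\infty\le5L^2$, so
$$\|x'-x\|\le\sqrt n\,(5L^2+TL)\le L^5=R/L. \qquad∎$$
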